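\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\XX}{\mathsf X}
\newcommand{\dist}{\mathsf d}
\newcommand{\mass}{\mathsf m}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Alg}{\mathcal A}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\Reg}{\mathcal R}
\newcommand{\DD}{\mathrm D}
\newcommand{\de}{\,\mathrm d}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\rcap}{\mathrm{cap}}
\newcommand{\eps}{\varepsilon}
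\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[RCD spaces in the fine topology]{$\RCD$ spaces are Riemannian manifolds\\ in the fine topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\RCD(K,N)$ space, collapsed or not, is the completion of a weighted Riemannian manifold with Sobolev coefficients, whose charts are open in the fine topology. Functions of bounded variation are Euclidean $\BV$ functions in these charts, and the relaxation theorem of Ambrosio--Dal Maso extends to compact $\RCD(K,N)$ spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Charts on $\RCD$ spaces}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,N)$ space with $N<\infty$. The structure theory that began with Cheeger--Colding \cite{CC}, see \cite{MN,GP1,BS}, provides an integer $n\le N$, the essential dimension, such that $\mass$ is concentrated on the set $\Reg_n$ of points whose only tangent cone is $\RR^n$. Up to a null set, $\Reg_n$ is covered by countably many Borel sets that are bi-Lipschitz to subsets of $\RR^n$. On these sets $\mass=\Theta_n\HH^n$, where
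\[
\Theta_n(x):=\lim_{r\searrow0}\frac{\mass(B_r(x))}{\omega_nr^n}.
\]
We write $\Reg_n^*$ for the part of $\Reg_n$ where this limit exists and is positive and finite. For a long time it was hoped that more is true.
\begin{center}
\textbf{Manifold property}: an open dense subset of $\XX$ is an $n$-dimensional manifold.
\end{center}
This holds in the non-collapsed case $n=N$ \cite{CC,DPG}, where bi-Lipschitz charts around regular points are constructed in the recent preprint \cite{OAI}. See also \cite{HZ} for a regularity theory under a lower bound on the injectivity radius. In general the property is false. Hupp--Naber--Wang \cite{HNW} found collapsed Ricci limit spaces in which no non-empty open set is a topological manifold.
\smallskip

Borel charts are a poor substitute for open ones. One cannot integrate by parts in them, so a Sobolev or $\BV$ function read in such a chart has no distributional derivative. For this reason the main theorems on $\BV$ functions have been proved anew in the $\RCD$ setting. De Giorgi's theorem was obtained by Bru\`e--Pasqualetto--Semola \cite{BPS1,BPS2}, and Alberti's Rank-One Theorem \cite{Alb} by Antonelli--Brena--Pasqualetto \cite{ABP}, who identify the lack of open charts as their main difficulty.

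The same obstacle affects the regularity of the density. Ren \cite{Ren} recently showed that $\log\Theta_n\in L^2_{\rm loc}(\mass)$ and that its distributional derivative along the gradient of a test function $f$ is $\Delta f-\tr\Hess f$. That result concerns directional derivatives and does not provide a Sobolev gradient.

\subsection{Main result}
We show that the manifold property holds on every $\RCD(K,N)$ space once the metric topology is replaced, on $\XX$ and on $\RR^n$, by the fine topology of potential theory. A set is finely open if its complement is thin, in the sense of Wiener's criterion, at each of its points.

A finely open set $U$ may have empty interior. Nevertheless it supports many Sobolev functions, namely the space $W^{1,2}_0(U)$ of those vanishing quasi everywhere (q.e.) outside $U$, and these can be used to integrate by parts. The definitions are in Section \ref{sec:prel}.

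If $u\colon U\to\RR^n$ is injective, we denote by $\hat f$ the function equal to $f\circ u^{-1}$ on $u(U)$ and to zero elsewhere. We denote by $\HH^{-s}$ the Hausdorff measure of codimension $s$, built with the gauge $\mass(B_r(x))/r^s$.

\begin{thm}[Fine manifold structure]\label{thm:main}
Let $(\XX,\dist,\mass)$ be an $\RCD(K,N)$ space of essential dimension $n$. There are countably many charts $(U,u)$, with $U\subseteq\Reg_n^*$ Borel and $u\in\Test(\XX)^n$, each of which has the following properties. Put $V:=u(U)$.
\begin{enumerate}[label=\rm\roman*)]
\item The sets $U\subseteq\XX$ and $V\subseteq\RR^n$ are finely open. The map $u\colon U\to V$ is bi-Lipschitz and is a homeomorphism for the fine topologies.
\item The map $f\mapsto\hat f$ is an isomorphism from $W^{1,2}_0(U)$ onto $W^{1,2}_0(V)$. There are a uniformly elliptic Riemannian metric $g$ and a function $\Phi$ on $\RR^n$, with $g_{ab}-\delta_{ab},\Phi\in W^{1,2}(\RR^n)\cap L^\infty(\RR^n)$, such that
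\[
u_*(\mass\llcorner U)=e^{-\Phi}\vol_g\llcorner V,\qquad \Theta_n=e^{-\Phi\circ u}\ \text{ on }U,
\]
and $|\nabla f|=|\mathrm d\hat f|_g\circ u$ holds $\mass$-a.e.\ on $U$ for every $f\in W^{1,2}_0(U)$.
\item In the chart, the covariant derivative of $\XX$ is the Levi-Civita connection of $g$, and the divergence is that of $e^{-\Phi}\vol_g$. Moreover
\[
\Ric_g+\Hess_g\Phi-\frac{\mathrm d\Phi\otimes\mathrm d\Phi}{N-n}\ge Kg
\]
in the distributional sense on $V$, that is, when tested with vector fields whose components lie in $W^{1,2}_0(V)\cap L^\infty$. If $N=n$, then $\mathrm d\Phi=0$ a.e.\ on $V$ and the fraction is omitted.
\end{enumerate}
The union $M$ of the sets $U$ has the following properties.
\begin{enumerate}[label=\rm\roman*),start=4]
\item $\HH^{-s}(\Reg_n\setminus M)=0$ for every $s\in(0,2)$. The measure $\mass$ and the total variation of every $\BV$ function are concentrated on $M$.
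\item Let $f\colon M\to\RR$. Suppose that in every chart $\hat f$ agrees q.e.\ on $V$ with some $\phi\in W^{1,2}(\RR^n)\cap L^\infty$ such that $|\mathrm d\phi|_g\le1$ a.e.\ on $V$. Then $f$ agrees $\mass$-a.e.\ with a $1$-Lipschitz function on $\XX$.
\end{enumerate}
\end{thm}

Item v) says that $\dist$ is the intrinsic distance of $g$. In this sense $\XX$ is the completion of the weighted Riemannian manifold $M$. Up to a polar set, $M$ is the set where the capacitary tangent module of \cite{DGP} has dimension $n$. Item iii) should be compared with \cite{MR}, where synthetic and distributional Ricci bounds are related on spaces that are assumed to be manifolds.

Theorem \ref{thm:main} is sharp in two respects. By \cite{HNW}, the fine topology cannot be replaced by the metric one. By the example in Appendix \ref{sec:app}, item iv) can fail for $s=2$.

We prove no new bound on the singular set $\XX\setminus\Reg_n$, which in the collapsed case can have Hausdorff dimension larger than $n$ \cite{PW}. We also do not know whether $\Reg_n\setminus M$ is always polar.
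\smallskip

The charts identify functions of bounded variation as well. For $F\in\BV(\XX)^k$, let $\nu_F$ be the polar vector field of $\DD F$ introduced in \cite{BPS1,BG}. In a chart we put $\rho:=e^{-\Phi}\sqrt{\det g}$, and we let $E_1,\dots,E_n$ be the frame dual to $\nabla u^1,\dots,\nabla u^n$.

\begin{thm}\label{thm:BV}
Let $(U,u)$ be a chart and let $\zeta\in W^{1,2}_0(U)\cap L^\infty$. If $F\in(\BV(\XX)\cap L^2)^k$, then $\widehat{\zeta F}\in\BV(\RR^n)^k$ and
\begin{equation}\label{eq:BV}
\DD_a\widehat{\zeta F}=\hat F\,\partial_a\hat\zeta\,\LL^n+\rho^{-1}u_*\big(\zeta\,E_a\cdot\nu_F\,|\DD F|\big),\qquad a=1,\dots,n.
\end{equation}
Conversely, if $H\in(\BV(\RR^n)\cap L^2)^k$, then $\zeta\,(H\circ u)\in\BV(\XX)^k$.
\end{thm}

The Rank-One Theorem of \cite{ABP} now follows directly from Alberti's theorem, see Remark \ref{rem:rank}. We also obtain the classical application of Alberti's theorem, the relaxation formula of Ambrosio--Dal Maso \cite{ADM}. For convex scalar integrands on metric spaces see \cite{HKLL}.

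Let $f\colon\RR^{k\times n}\to[0,\infty)$ be continuous and quasiconvex, with $f(A)\le C(1+|A|)$ and $f(AQ)=f(A)$ for all $Q\in O(n)$. Put $f^\infty(A):=\limsup_{t\to\infty}f(tA)/t$. By invariance, $f$ and $f^\infty$ can be evaluated on $k$-tuples of vector fields, using any orthonormal frame. Writing $|\DD F|=\alpha\mass+|\DD F|^s$, we set
\[
\FF_f(F,B):=\int_Bf(\alpha\nu_F)\de\mass+\int_Bf^\infty(\nu_F)\de|\DD F|^s.
\]

\begin{thm}[Relaxation]\label{thm:relax}
Let $\XX$ be a compact $\RCD(K,N)$ space and let $F\in(\BV(\XX)\cap L^2)^k$. If $F_i\in W^{1,2}(\XX)^k$, $F_i\to F$ in $L^2$ and $\sup_i\int|\nabla F_i|\de\mass<\infty$, then
\[
\FF_f(F,\XX)\le\liminf_{i\to\infty}\int_\XX f(\nabla F_i)\de\mass.
\]
Moreover $\int_\XX f(\nabla P_tF)\de\mass\to\FF_f(F,\XX)$ as $t\searrow0$, where $P_t$ is the heat flow.
\end{thm}

\subsection{Outline of the proof}
Take $n$ test functions $u=(u^1,\dots,u^n)$, with Gram matrix $G$. A familiar blow-up argument, compare \cite{CC,MN,BPS1}, shows that $u$ is locally bi-Lipschitz on $\{\det G>0\}$ outside a set of small capacity. Since the exceptional set is small in capacity, there are Sobolev cut-off functions $\eta$ supported where $u$ is bi-Lipschitz.

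The fields $\eta E_a$ have divergence in $L^2$, and therefore $u_*(\eta\mass)$ has a $\BV$ density. This is the classical fact that top-dimensional normal currents in $\RR^n$ are $\BV$ functions, see \cite{AK}. Currents have been used in related ways on $\RCD$ spaces in \cite{GP1,BGe}.

A priori this density may be unbounded and may approach zero, so its regularity cannot yet be pulled back to $\XX$. The main step is Proposition \ref{prop:density}. We mollify the density in $\RR^n$ and bound the logarithmic derivative of the mollification by a maximal function on $\XX$. Ren \cite{Ren} uses a bound of this type for a different regularization. Here it shows that the logarithm of the density converges quasi everywhere to a finite limit, which is a Sobolev function on suitable quasi-open sets.

On those sets $u$ preserves Lebesgue points. In Proposition \ref{prop:transfer} we deduce in turn that it preserves Sobolev spaces, polar sets and thinness. No topological degree or orientation is needed.

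\subsection*{Structure of the paper}
Section \ref{sec:prel} collects the facts that we use from potential theory and from the theory of $\RCD$ spaces. We study the density in Section \ref{sec:density} and the charts in Section \ref{sec:charts}, and we prove Theorem \ref{thm:main} in Section \ref{sec:manifold}. Theorems \ref{thm:BV} and \ref{thm:relax} are proved in Section \ref{sec:BV}. Appendix \ref{sec:app} contains the example.

\section{Preliminaries}\label{sec:prel}
Throughout, $(\XX,\dist,\mass)$ is an $\RCD(K,N)$ space with full support and essential dimension $n\ge1$. It is proper, geodesic and uniformly locally doubling, and it supports a local Poincar\'e inequality. The letters $c,C$ denote positive constants. Repeated coordinate indices are summed.

\subsection{Capacity and fine topology}
Everything in this subsection applies both to $\XX$ and to $\RR^n$. We refer to \cite{BB,FOT}, and to \cite{BB2} for the passage from global to local assumptions.

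The capacity $\capa(E)$ is the infimum of $\|e\|^2_{W^{1,2}}$ over the functions $0\le e\le1$ that equal $1$ on a neighbourhood of $E$. A set is \emph{polar} if it has zero capacity, and \emph{q.e.} means outside a polar set. A set $\Omega$ is \emph{quasi-open} if there are open sets $O$ of arbitrarily small capacity such that $\Omega\cup O$ is open. Our quasi-open sets, and the polar sets that we remove from them, are always Borel.

Sobolev functions are identified with quasi-continuous Borel representatives. We put
\[
\Alg:=W^{1,2}\cap L^\infty,\qquad W^{1,2}_0(\Omega):=\{f\in W^{1,2}:f=0\text{ q.e.\ outside }\Omega\},\qquad\Alg_0(\Omega):=\Alg\cap W^{1,2}_0(\Omega).
\]
The maximal operator $\MM f(x):=\sup_{r\le1}\fint_{B_r(x)}|f|\de\mass$ is bounded on $L^2$. We call $f$ \emph{tame} on a compact set $Z$ if $f|_Z$ is continuous and
\[
\lim_{r\searrow0}\,\sup_{x\in Z}\fint_{B_r(x)}|f-f(x)|\de\mass=0 .
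\]
Let $\rcap(\cdot,\cdot)$ be the variational $2$-capacity. A set $E$ is \emph{thin} at $x$ if
\[
\int_0^{r_0}\frac{r^2\,\rcap(E\cap B_r(x),B_{2r}(x))}{\mass(B_r(x))}\,\frac{\mathrm dr}r<\infty\qquad\text{for some }r_0>0.
\]
A set is \emph{finely open} if its complement is thin at each of its points. We use four standard facts.
\begin{enumerate}[label=(P\arabic*)]
\item A sequence converging in $W^{1,2}$ has a subsequence converging q.e. By Mazur's lemma, if a sequence is bounded in $W^{1,2}$ and converges q.e., then its pointwise limit is the quasi-continuous representative of its weak limit. Quasi-continuous functions that agree a.e.\ on a quasi-open set agree q.e.\ on it.
\item If $f\in W^{1,2}$, there are open sets $O$ of arbitrarily small capacity such that $f$ is tame on every compact set disjoint from $O$. In particular, q.e.\ $x$ is a Lebesgue point of $f$ with value $f(x)$. This follows from the density of Lipschitz functions and the inequality $\capa(\{\MM f>\lambda\})\le C\lambda^{-2}\|f\|^2_{W^{1,2}}$ of \cite{KL}.
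\item Sobolev functions are finely continuous q.e. Hence $\{f>0\}$ becomes finely open after a polar set is removed. Removing further polar sets preserves fine openness.
\item (Maz'ya's inequality) For $f\in W^{1,2}$ and small $r$,
\[
\rcap\big(\{f=0\}\cap B_r(x),B_{2r}(x)\big)\fint_{B_{2r}(x)}f^2\de\mass\le C\int_{B_{2r}(x)}|\nabla f|^2\de\mass .
\]
\end{enumerate}
If $0\le e_j\le1$ and $e_j\to0$ in $W^{1,2}$, then $fe_j\to0$ in $W^{1,2}$ for every $f\in\Alg$, by dominated convergence. We use this without further mention.

\begin{lem}\label{lem:cutoff}
Let $\Omega$ be quasi-open and let $f$ be a finite family of Sobolev functions. Up to a polar set, $\Omega$ is a countable union of quasi-open sets $\Omega_j$ with the following property. There are a compact set $Z_j\subseteq\Omega$ on which $f$ is tame, and a function $\eta_j\in\Alg$ with $\chi_{\Omega_j}\le\eta_j\le\chi_{Z_j}$.
\end{lem}
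\begin{proof}
Choose open sets $O_i$ as in (P2) such that $\Omega\cup O_i$ is open. Choose them so small that there are functions $0\le e_i\le1$ with $e_i=1$ on $O_i$ and $e_i\to0$ q.e. Take countably many Lipschitz functions $0\le\psi\le1$ with compact support in $\Omega\cup O_i$, such that the sets $\{\psi=1\}$ cover $\Omega\cup O_i$. Then $\{\psi(1-e_i)>1/2\}$, ${\rm spt}\,\psi\setminus O_i$ and $\min\{2\psi(1-e_i),1\}$ serve as $\Omega_j$, $Z_j$ and $\eta_j$.
\end{proof}

For sufficiently small $c_j>0$, the series $\zeta:=\sum_jc_j\eta_j$ converges in $W^{1,2}$, takes values in $[0,1]$, vanishes outside $\Omega$ and is positive q.e.\ on $\Omega$. We call $\zeta$ a \emph{defining function} of $\Omega$. By (P2) and (P3), q.e.\ point of $\Omega$ is a point of density one and a fine interior point.

\begin{lem}\label{lem:dense}
Let $0\le\zeta\in\Alg$ and suppose that $\Omega:=\{\zeta>0\}$ is bounded. Then $\zeta\Alg$ is dense in $W^{1,2}_0(\Omega)$.
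\end{lem}
\begin{proof}
It suffices to approximate $(f-\eps)^+$, where $0\le f\in\Alg_0(\Omega)$ and $\eps>0$. Take open sets $O_i$ with $\capa(O_i)\to0$, on whose complements $f$ and $\zeta$ are continuous and $f$ vanishes outside $\Omega$. Take $0\le e_i\le1$ with $e_i=1$ on $O_i$ and $e_i\to0$ in $W^{1,2}$. Then $f_i:=(f-\eps)^+(1-e_i)$ converges to $(f-\eps)^+$. It vanishes outside the compact set $\{f\ge\eps\}\setminus O_i$, on which $\zeta\ge c_i$ for some $c_i>0$. Hence $f_i=\zeta\cdot f_i/\max\{\zeta,c_i\}\in\zeta\Alg$.
\end{proof}

\subsection{$\RCD$ spaces}
\subsubsection{Sobolev calculus}
We use the calculus of \cite{Gig}. The algebra $\Test(\XX)$ consists of the bounded Lipschitz functions $f\in D(\Delta)$ with $\Delta f\in\Alg$. The tangent module has constant dimension $n$ \cite{GP2,BS}. For $u\in\Test(\XX)^n$, the Gram matrix $G=G_u$ has entries $G^{ab}:=\nabla u^a\cdot\nabla u^b\in\Alg$, and
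\begin{equation}\label{eq:koszul}
2\Hess u^c(\nabla u^a,\nabla u^b)=\nabla u^a\cdot\nabla G^{bc}+\nabla u^b\cdot\nabla G^{ac}-\nabla u^c\cdot\nabla G^{ab}.
\end{equation}
Call a vector field \emph{admissible} if it is a finite sum of fields $h\nabla f$ with $h\in\Alg$ and $f\in\Test(\XX)$. Every $h\in\Alg$ is the limit, in $W^{1,2}$ and q.e., of uniformly bounded test functions. In particular, admissible fields belong to $H^{1,2}_H(T\XX)$. Gigli's formula for the total mass of the Ricci measure \cite[Theorem 3.6.7]{Gig} and Han's lower bound for it \cite{Han} give, for admissible $Y$,
\begin{equation}\label{eq:han}
\int(\dive Y)^2-\tr(\nabla Y\circ\nabla Y)\de\mass\ge\int K|Y|^2+\frac{(\tr\nabla Y-\dive Y)^2}{N-n}\de\mass.
\end{equation}
If $N=n$, then $\tr\nabla Y=\dive Y$ and the last term is omitted.

\subsubsection{$\BV$ calculus}
Let $F\in\BV(\XX)^k$. The measure $|\DD F|$ vanishes on $\HH^{-1}$-null sets \cite{Amb} and on polar sets, and it is concentrated on $\Reg_n$ \cite{BPS1,BPS2}. By \cite{BG}, see also \cite[Theorem 1.1]{ABP}, there is a $k$-tuple $\nu_F$ in the capacitary tangent module, of norm one $|\DD F|$-a.e., such that
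\begin{equation}\label{eq:GG}
\int F\dive Y\de\mass=-\int Y\cdot\nu_F\de|\DD F|
\end{equation}
for every test vector field $Y$. If $F\in L^2$, the approximation just described extends \eqref{eq:GG} to admissible fields.

\subsubsection{Splitting maps}
Multiplying the harmonic splitting maps of \cite{BPS1} by test cut-off functions, one obtains the following. If $x\in\Reg_n$ and $\eps>0$, then for every small $r$ there is $u\in\Test(\XX)^n$ with
\begin{equation}\label{eq:split}
\fint_{B_{2r}(x)}|G_u-I|+r^2|\nabla G_u|^2\de\mass\le\eps .
\end{equation}
The next lemma is a version of the well-known converse.

\begin{lem}\label{lem:blowup}
Let $u\in\Test(\XX)^n$, and let $Z\subseteq\{\det G>0\}$ be a compact set on which $G$ is tame. If $x_i\in Z$ and $r_i\searrow0$, then along a subsequence
\[
\big(\XX,\dist/r_i,\mass/\mass(B_{r_i}(x_i)),x_i\big)\to(\RR^n,\dist_e,\omega_n^{-1}\LL^n,0)
\]
in the pointed measured Gromov--Hausdorff sense, in such a way that the maps
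\[
v_i:=r_i^{-1}G(x_i)^{-1/2}(u-u(x_i))
\]
converge locally uniformly to the identity. In particular, $u$ is bi-Lipschitz on every subset of $Z$ of sufficiently small diameter.
\end{lem}
\begin{proof}
In the rescaled spaces the $v_i$ are uniformly Lipschitz and their Laplacians tend to zero uniformly. By tameness, their Gram matrices tend to $I$ in $L^1$ on every ball centred at $x_i$. By compactness and \cite{AH}, a subsequence converges, locally uniformly and locally strongly in $W^{1,2}$, to $n$ harmonic functions with orthonormal gradients on an $\RCD(0,N)$ space.

By the functional splitting theorem \cite[Lemma 1.21]{ABS}, these functions are the coordinates of a factor $\RR^n$. The essential dimension is lower semicontinuous \cite{Kit}, so the other factor is a point. For the last assertion, argue by contradiction with $r_i=\dist(x_i,y_i)$ and note that $|v_i(y_i)|\to1$.
\end{proof}

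\section{Main results}

\subsection{Sobolev regularity of the density}\label{sec:density}
Let $u$ and $Z$ be as in Lemma \ref{lem:blowup}. Choose a smooth matrix-valued map $\Psi$, with compact support in the invertible matrices, such that $\Psi(G)=G^{-1}$ on $Z$. The fields
\[
E_a:=\Psi_{ab}(G)\nabla u^b
\]
are bounded and admissible, so $\dive E_a\in L^2$. We write $E_af:=E_a\cdot\nabla f$. For $\phi\in C_c^\infty(\RR^n)$ we have $E_a(\phi\circ u)=(\partial_a\phi)\circ u$ a.e.\ on $Z$. Integrating by parts on $\XX$, we obtain
\begin{equation}\label{eq:push}
\partial_a\,u_*(f\mass)=u_*\big(\dive(fE_a)\,\mass\big)\qquad\text{for every $f\in\Alg$ that vanishes a.e.\ outside }Z,
\end{equation}
in the sense of distributions on $\RR^n$. Note that $\dive(fE_a)=0$ a.e.\ on $\{f=0\}$.

\begin{defn}\label{def:pre}
A \emph{pre-chart} is a pair $(U,u)$, with $U$ quasi-open and $u\in\Test(\XX)^n$, for which there are a compact set $Z\supseteq U$ and a function $w\in\Alg$ with the following properties. Put $V:=u(U)$.
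\begin{enumerate}[label=(\alph*)]
\item $Z$ is as in Lemma \ref{lem:blowup}, and $u|_Z$ is bi-Lipschitz.
\item $u_*(e^{-w}\mass\llcorner U)=\LL^n\llcorner V$.
\item For every $x\in U$, the set $U$ has density one at $x$, the set $V$ has density one at $u(x)$, and $\Theta_n(x)=e^{w(x)}\sqrt{\det G(x)}$.
\end{enumerate}
\end{defn}

Whenever (a) holds, we denote by $L\ge1$ a common bound for the Lipschitz constants of $u$ and $(u|_Z)^{-1}$ and for $|G^{-1/2}|$ on $Z$.

\begin{prop}\label{prop:density}
For every $u\in\Test(\XX)^n$, the set $\{\det G_u>0\}$ is covered, up to a polar set, by the domains of countably many pre-charts $(U,u)$.
\end{prop}
\begin{proof}
\textbf{Step 1: Localization.} Apply Lemma \ref{lem:cutoff} to $\{\det G>0\}$ and $G$. Then localize to small balls with Lipschitz cut-off functions and use Lemma \ref{lem:blowup}. It thus suffices to cover a quasi-open set $\Omega$ for which there are a set $Z$ as in (a) and a function $\eta\in\Alg$ with $\chi_\Omega\le\eta\le\chi_Z$.

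Apply Lemma \ref{lem:cutoff} again, this time to $\Omega$ and $\eta$. It suffices to cover a quasi-open set $\Omega'$ for which there are a compact set $Z'\subseteq\Omega$ on which $\eta$ is tame, and a function $\zeta\in\Alg$ with $\chi_{\Omega'}\le\zeta\le\chi_{Z'}$.

By \eqref{eq:push}, the derivatives of the measure $u_*(\eta\mass)$ are finite measures. Hence $u_*(\eta\mass)=\sigma\LL^n$ for some $\sigma\in\BV(\RR^n)$. Let $\varphi$ be a smooth radial probability density that is positive exactly on the open unit ball. Put $\varphi_r:=r^{-n}\varphi(\cdot/r)$ and $\sigma_r:=\sigma*\varphi_r$. Then
\begin{equation}\label{eq:ae}
\sigma_r\circ u\to\sigma\circ u\in(0,\infty)\qquad\mass\text{-a.e.\ on }\Omega.
\end{equation}

\textbf{Step 2: The logarithmic derivative.} Put $h:=\sum_a|\dive(\eta E_a)|$. This function lies in $L^2$ and vanishes a.e.\ outside $Z$. On $Z'$ the function $\eta$ is tame and equal to $1$. Together with the doubling property, this gives $r_0\in(0,1/L)$ such that
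\[
\sigma_r(u(x))\ge cr^{-n}\int_{B_{r/(2L)}(x)}\eta\de\mass\ge cr^{-n}\mass(B_{Lr}(x))\qquad\text{for }x\in Z',\ r\le r_0.
\]
On the other hand $Z\cap u^{-1}(B_r(u(x)))\subseteq B_{Lr}(x)$, so \eqref{eq:push} gives
\[
|\nabla\sigma_r|(u(x))\le Cr^{-n}\int_{B_{Lr}(x)}h\de\mass.
\]
Dividing, we obtain
\begin{equation}\label{eq:log}
|\nabla\log\sigma_r|\circ u\le C\MM h\qquad\text{on }Z',\text{ for }r\le r_0.
\end{equation}

\textbf{Step 3: Convergence quasi everywhere.} For an integer $k\ge1$, let $T_k(t):=\max\{-k,\min\{k,\log t\}\}$. This is a Lipschitz function on $[0,\infty)$. By \eqref{eq:log}, the functions $f_{k,r}:=\zeta\,T_k(\sigma_r\circ u)\in\Alg$ satisfy
\begin{equation}\label{eq:grad}
|\nabla f_{k,r}|\le|T_k(\sigma_r\circ u)|\,|\nabla\zeta|+C\MM h\le k|\nabla\zeta|+C\MM h .
\end{equation}
The last bound lies in $L^2$ and is inherited by maxima and minima over finitely many values of $r$. Since $f_{k,r}(x)$ is continuous in $r$, its upper and lower limits as $r\searrow0$ are iterated monotone limits of such maxima and minima. By (P1), both limits are quasi-continuous Sobolev functions. They agree a.e.\ by \eqref{eq:ae}, and therefore q.e.

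Thus $w_k:=\lim_{r\searrow0}f_{k,r}$ exists q.e.\ and belongs to $\Alg$. Passing to the weak limit in the first inequality of \eqref{eq:grad}, we find
\[
|\nabla w_k|\le|T_k(\sigma\circ u)|\,|\nabla\zeta|+C\MM h,
\]
with $C$ independent of $k$. By \eqref{eq:ae} and dominated convergence, $w_k/k\to0$ in $W^{1,2}$, and hence q.e.\ along a subsequence. So the quasi-open sets $\Omega'\cap\{|w_k|<k\}$ cover $\Omega'$ up to a polar set.

Fix $k$, and put $w:=w_k$ and $U:=\Omega'\cap\{|w|<k\}$. After removing a polar set from $U$, we may assume that every $x\in U$ is a point of density one of $U$, is a Lebesgue point of $w$ with value $w(x)$, and satisfies
\begin{equation}\label{eq:every}
\lim_{r\searrow0}\sigma_r(u(x))=e^{w(x)}.
\end{equation}

\textbf{Step 4: Conclusion.} Since \eqref{eq:every} holds at every point of $U$, we have $\sigma=e^{w\circ u^{-1}}$ at $\LL^n$-a.e.\ point of $V$. As $u$ is injective on $Z$ and $\eta=1$ on $U$, we also have $u_*(\mass\llcorner U)=\sigma\LL^n\llcorner V$. This proves (b).

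Fix $x\in U$ and put $z:=u(x)$. By Lemma \ref{lem:blowup},
\[
\frac{r^n\sigma_r(z)}{\mass(B_r(x))}=\frac1{\mass(B_r(x))}\int_{B_{2Lr}(x)}\varphi\Big(\frac{u-z}r\Big)\eta\de\mass
\to\frac1{\omega_n}\int_{\RR^n}\varphi(G(x)^{1/2}y)\de y=\frac1{\omega_n\sqrt{\det G(x)}}.
\]
With \eqref{eq:every}, this gives the formula for $\Theta_n(x)$. It follows that
\[
\big|\sigma_r(z)-e^{w(x)}(\varphi_r*\chi_V)(z)\big|\le\frac C{r^n}\Big(\mass(B_{Lr}(x)\setminus U)+\int_{B_{Lr}(x)}|w-w(x)|\de\mass\Big)\to0 .
\]
Hence $(\varphi_r*\chi_V)(z)\to1$, so $V$ has density one at $z$. This proves (c).
\end{proof}

\subsection{Fine charts}\label{sec:charts}
Let $(U,u)$ be a pre-chart. Properties (a)--(c) imply that, for every $x\in U$, every bounded Borel function $f$ and every $\ell\in\RR$,
\begin{equation}\label{eq:leb}
\lim_{r\searrow0}\fint_{B_r(x)}|f-\ell|\de\mass=0\quad\Longleftrightarrow\quad\lim_{r\searrow0}\fint_{B_r(u(x))}|\hat f-\ell|\de\LL^n=0 .
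\end{equation}
Applied to characteristic functions, this shows that every quasi-open subset of $U$ is again the domain of a pre-chart, once a polar set is removed.

\begin{prop}\label{prop:transfer}
Let $(U,u)$ be a pre-chart. After a polar set is removed from $U$, the following hold.
\begin{enumerate}[label=\rm\roman*)]
\item $V$ is quasi-open, and a set $P\subseteq U$ is polar if and only if $u(P)$ is polar.
\item The map $f\mapsto\hat f$ is an isomorphism from $W^{1,2}_0(U)$ onto $W^{1,2}_0(V)$ that respects quasi-continuous representatives. Moreover
\begin{equation}\label{eq:chain}
\partial_a\hat f=\widehat{E_af},\qquad\text{and}\qquad\dive E_a=E_aw\ \text{ a.e.\ on }U.
\end{equation}
\item $U$ and $V$ are finely open, and $u\colon U\to V$ is a homeomorphism for the fine topologies.
\end{enumerate}
\end{prop}
\begin{proof}
Removing a polar set from $U$ changes both $U$ and $V$ by null sets, so it preserves (a)--(c).

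\textbf{Step 1: An embedding.} Let $f\in\Alg_0(U)$. By (b), $\hat f\LL^n=u_*(fe^{-w}\mass)$. So \eqref{eq:push} shows that $\hat f\in W^{1,2}(\RR^n)$, with
\[
\partial_a\hat f=(E_af+q_af)^\wedge,\qquad q_a:=\dive E_a-E_aw\in L^2.
\]
Apply this also to $f^2$ and compare with $\partial_a(\hat f^2)=2\hat f\partial_a\hat f$. We find $q_af^2=0$. Taking for $f$ a defining function of $U$, we conclude that $q_a=0$ a.e.\ on $U$. This proves \eqref{eq:chain} for bounded $f$.

The tangent module has dimension $n$, so $|\nabla f|^2=G^{ab}E_af\,E_bf$ a.e.\ on $U$. Hence the Sobolev norms of $f$ and $\hat f$ are comparable. By truncation, $f\mapsto\hat f$ is an isomorphism from $W^{1,2}_0(U)$ onto a closed subspace $R\subseteq W^{1,2}(\RR^n)$, and \eqref{eq:chain} holds in general.

\textbf{Step 2: The image is quasi-open.} Let $\zeta=\sum_jc_j\eta_j$ be a defining function of $U$. Each $\hat\eta_j$ vanishes outside a compact subset of $V$. By Step 1 and (P1), the quasi-continuous representative of $\hat\zeta$ therefore vanishes q.e.\ outside $V$.

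Remove from $U$ the polar set of points that are not Lebesgue points of $\zeta$ with positive value. By \eqref{eq:leb}, this removes from $V$ exactly the points that are not Lebesgue points of $\hat\zeta$ with positive value. By (P2), the new $V$ differs by a polar set from the set where the quasi-continuous representative of $\hat\zeta$ is positive. So it is quasi-open.

\textbf{Step 3: The range.} If $f\in\Alg$, then $|\widehat{\zeta f}|\le C\hat\zeta$, so $\widehat{\zeta f}\in W^{1,2}_0(V)$. Lemma \ref{lem:dense} gives $R\subseteq W^{1,2}_0(V)$.

Conversely, let $\phi\in W^{1,2}(\RR^n)\cap L^\infty$, with mollifications $\phi_j$. Then $\hat\zeta\phi_j=(\zeta\,(\phi_j\circ u))^\wedge$ lies in $R$ and converges to $\hat\zeta\phi$ in $W^{1,2}$. Lemma \ref{lem:dense}, now in $\RR^n$, gives $R=W^{1,2}_0(V)$.

\textbf{Step 4: Polar sets.} Let $P\subseteq U$ be polar. Take $0\le e_j\le1$, equal to $1$ near $P$, with $e_j\to0$ in $W^{1,2}$. Then $\widehat{\zeta e_j}\to0$ in $W^{1,2}(\RR^n)$. By \eqref{eq:leb}, at each point of $u(P)$ these functions have a positive Lebesgue value that does not depend on $j$. By (P1) and (P2), $u(P)$ is polar. The converse follows in the same way, using Step 3.

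Together with \eqref{eq:leb} and (P2), this shows that $\hat f$ is quasi-continuous for $f\in\Alg_0(U)$. By truncation, the same holds for $f\in W^{1,2}_0(U)$.

\textbf{Step 5: Fine topologies.} By (P3) and Step 4, we can remove a further polar set so that $U$ and $V$ are both finely open. Let $W\subseteq U$ be finely open, let $x\in W$ and put $z:=u(x)$. For small $r$ set
\[
\gamma(r):=\rcap\big(B_{4Lr}(x)\setminus W,B_{8Lr}(x)\big)+r^n .
\]
We claim that
\begin{equation}\label{eq:wiener}
\rcap\big(B_r(z)\setminus u(W),B_{2r}(z)\big)\le C\gamma(r).
\end{equation}
The left-hand side is always at most $Cr^{n-2}$. So we may assume that $\gamma(r)\le\delta r^{n-2}$, for a small fixed $\delta>0$.

Choose $0\le e\le1$, equal to $1$ on $B_{4Lr}(x)\setminus W$ and to $0$ outside $B_{8Lr}(x)$, with $\int|\nabla e|^2\de\mass\le\gamma(r)$. By the Poincar\'e inequality, $\int e^2\de\mass\le C\delta r^n$. Let $\psi$ be Lipschitz, equal to $1$ on $B_{2Lr}(x)$ and supported in $B_{4Lr}(x)$. The function $f:=\psi(1-e)$ vanishes outside $W$. Hence $\hat f$ vanishes q.e.\ outside $u(W)$, and
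\[
\int_{B_{2r}(z)}|\nabla\hat f|^2\de\LL^n\le C\gamma(r),\qquad\fint_{B_{2r}(z)}\hat f^2\de\LL^n\ge\frac12 .
\]
The second bound holds for small $\delta$ and $r$, because $V$ has density one at $z$. Now (P4) gives \eqref{eq:wiener}.

Since $\mass(B_r(x))$ is comparable to $r^n$, \eqref{eq:wiener} shows that $\RR^n\setminus u(W)$ is thin at $z$. Thus $u$ maps finely open sets to finely open sets. Every property used here is symmetric in $U$ and $V$, so the same is true of $u^{-1}$.
\end{proof}

\subsection{The manifold structure}\label{sec:manifold}
Choose a countable family $\mathcal U\subseteq\Test(\XX)^n$ such that $\{\det G_u:u\in\mathcal U\}$ is $W^{1,2}$-dense in $\{\det G_u:u\in\Test(\XX)^n\}$. For each $u\in\mathcal U$, cover $\{\det G_u>0\}$ q.e.\ by pre-charts $(U_0,u)$ satisfying the conclusions of Proposition \ref{prop:transfer}.

By Lemma \ref{lem:cutoff}, each $U_0$ is covered q.e.\ by countably many quasi-open sets $U$ for which there is $\eta\in\Alg_0(U_0)$ with $\chi_U\le\eta\le1$. We remove a polar set from each $U$ so that Proposition \ref{prop:transfer} holds for $(U,u)$ as well. These pairs are our charts, and $M$ is the union of their domains. By (P1),
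\begin{equation}\label{eq:max}
\{\det G_u>0\}\setminus M\ \text{ is polar, for every }u\in\Test(\XX)^n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Items i) and ii).} We have $U\subseteq\Reg_n^*$ by Lemma \ref{lem:blowup} and property (c). Taking hats with respect to $U_0$, define
\[
g^{-1}:=I+(\eta(G-I))^\wedge,\qquad\rho:=\exp\widehat{\eta w},\qquad\Phi:=\tfrac12\log\det g-\log\rho .
\]
On $U$ we have $g^{-1}\circ u=G$ and $\rho\circ u=e^w$. Both items now follow from Definition \ref{def:pre} and Proposition \ref{prop:transfer}.
\smallskip

\textbf{Item iii).} Let $Y=Y^aE_a$ with $Y^a\in\Alg_0(U)$. This field is admissible. We identify functions on $U$ with functions on $V$. Let $\Gamma^c_{ab}\in L^2(\RR^n)$ be the Christoffel symbols of $g$, and put $\beta_a:=\partial_a\log\rho=\Gamma^b_{ba}-\partial_a\Phi$. By \eqref{eq:chain},
\[
\dive Y=\partial_aY^a+\beta_aY^a.
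\]
By \eqref{eq:chain} again, \eqref{eq:koszul} is the coordinate formula for the $g$-Hessian of the $c$-th coordinate function. In other words, $\Hess u^c(E_a,E_b)=-\Gamma^c_{ab}$. The Leibniz rule for $Y=g_{ab}Y^a\nabla u^b$ then gives
\[
\nabla_aY^c=\partial_aY^c+\Gamma^c_{ab}Y^b,\qquad\text{and hence}\qquad\tr\nabla Y-\dive Y=\mathrm d\Phi(Y).
\]
The tensor
\[
(\Ric_g+\Hess_g\Phi)_{ab}=\partial_c\Gamma^c_{ab}-\partial_a\beta_b+\Gamma^c_{ab}\beta_c-\Gamma^c_{ad}\Gamma^d_{bc}
\]
lies in $W^{-1,2}+L^1$, so it can be paired with $\rho Y^aY^b\in W^{1,2}\cap L^\infty$. The pairing equals
\[
\int\Big(-2\Gamma^c_{ab}Y^b\partial_cY^a+\beta_b\partial_a(Y^aY^b)+(\beta_aY^a)^2-\Gamma^c_{ad}\Gamma^d_{bc}Y^aY^b\Big)\rho\de\LL^n .
\]
Subtracting this from the left-hand side of \eqref{eq:han} leaves
\[
\int\Big((\partial_aY^a)^2-\partial_aY^b\partial_bY^a+\beta_b(Y^b\partial_aY^a-Y^a\partial_aY^b)\Big)\rho\de\LL^n .
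\]
For smooth compactly supported $Y$ on $\RR^n$, the integrand is $\partial_b\big(\rho(Y^b\partial_aY^a-Y^a\partial_aY^b)\big)$, so the integral vanishes. By mollification it vanishes for our $Y$ too. Thus \eqref{eq:han} is precisely the claimed inequality.
\smallskip

\textbf{Item iv).} Fix $s\in(0,2)$. Let $\HH^{-s}_\delta$ be the premeasure defined by covers with balls of radius at most $\delta$. By doubling, $\HH^{-s}_\delta\le C\HH^{-s}_{10\delta}$ for $\delta\le1$.

Let $f\in W^{1,2}$, $\lambda>0$ and $r\le1$. Call $y\in B_r(x)$ \emph{good} if $t^s\fint_{B_t(y)}|\nabla f|^2\de\mass\le\lambda$ for all $t\le r$. By the Poincar\'e inequality on dyadic balls, the averages of $f$ over $B_t(y)$ converge at a good point as $t\searrow0$. Their limit differs from $\fint_{B_r(y)}f\de\mass$ by at most $C(\lambda r^{2-s})^{1/2}$. By the $5r$-covering lemma, the set $S$ of the remaining points satisfies
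\begin{equation}\label{eq:bad}
\HH^{-s}_{5r}(S)\le\frac C\lambda\int_{B_{2r}(x)}|\nabla f|^2\de\mass .
\end{equation}
For a polar set there is $f\in W^{1,2}$ whose averages diverge at each of its points. Letting $\lambda\to\infty$ in \eqref{eq:bad}, we see that polar sets are $\HH^{-s}$-null.

Now let $x\in\Reg_n$ and take $u$ as in \eqref{eq:split}. Apply the above to $f=G_u$ with $\lambda=\sqrt\eps\,r^{s-2}$. At good points the limit of the averages is within $C\eps^{1/4}$ of $I$. For small $\eps$, (P2) and \eqref{eq:max} show that q.e.\ good point lies in $M$. The right-hand side of \eqref{eq:bad} is at most $C\sqrt\eps\,\mass(B_r(x))/r^s$, and so
\[
\HH^{-s}_{5r}(B_r(x)\setminus M)=o\big(\mass(B_r(x))/r^s\big)\qquad\text{as }r\searrow0.
\]
Fix $\kappa>0$. The set $\Reg_n\setminus M$ is a countable union of bounded sets $A$, each with a radius $r_A\le1$ such that the left-hand side is at most $\kappa\,\mass(B_r(x))/r^s$ for $x\in A$ and $r\le r_A$. Take a cover of $A$ by balls of radius at most $\delta\le r_A/2$. Recentre each ball on $A$ and double its radius. This gives
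\[
\HH^{-s}_\delta(A)\le C\HH^{-s}_{10\delta}(A)\le C\kappa\,\HH^{-s}_\delta(A)<\infty .
\]
If $C\kappa<1$, then $\HH^{-s}(A)=0$. Hence $\HH^{-s}(\Reg_n\setminus M)=0$.

The remaining assertions follow from the case $s=1$. Indeed, $\mass$ and the total variations are concentrated on $\Reg_n$ and vanish on $\HH^{-1}$-null sets.
\smallskip

\textbf{Item v).} By truncation we may assume that $f$ is bounded. In each chart, apply Proposition \ref{prop:transfer} to $\hat\eta\phi$. It shows that $f$ agrees q.e.\ on $U$ with some $f_U\in W^{1,2}(\XX)$ such that $|\nabla f_U|\le1$ a.e.\ on $U$. Let $\zeta_U$ be a defining function of $U$.

Let $\pi$ be an optimal geodesic plan between the normalized restrictions of $\mass$ to two balls $B_r(x)$ and $B_r(y)$. By \cite{Raj}, we may take it with all time marginals at most $C\mass$.

For $\pi$-a.e.\ $\gamma$, we have $\gamma_t\in\Reg_n^*$ for $t=0,1$ and for a.e.\ $t$. By \cite[Proposition 3.2]{ABP}, which rests on \cite{Deng}, this then holds for every $t$. Since the speeds are bounded, the geodesics that meet a small ball $B_\tau(p)$ have $\pi$-measure at most $C\mass(B_{2\tau}(p))/\tau$. Hence $\pi$-a.e.\ geodesic avoids any given $\HH^{-1}$-null set. In particular it lies in $M$ and avoids any given polar set.

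Approximate $f_U$ and $\zeta_U$ by Lipschitz functions, rapidly in $W^{1,2}$ and q.e. We see that they are absolutely continuous along $\pi$-a.e.\ $\gamma$, with $|(f_U\circ\gamma)'|\le|\nabla f_U|(\gamma)\,|\dot\gamma|$. The sets $\{\zeta_U\circ\gamma>0\}$ form an open cover of $[0,1]$. Therefore $|f(\gamma_1)-f(\gamma_0)|\le\dist(\gamma_0,\gamma_1)$. Integrating with respect to $\pi$,
\[
\Big|\fint_{B_r(x)}f\de\mass-\fint_{B_r(y)}f\de\mass\Big|\le\dist(x,y)+2r.
\]
We conclude by letting $r\searrow0$ at Lebesgue points of $f$.
\end{proof}

\begin{rem}
By items iii) and v), the identity $\Delta=\tr\Hess$ holds on test functions if and only if $\Theta_n$ is a.e.\ constant. The two implications were first proved in \cite{BGHZ} and \cite{BGe}.
\end{rem}

\subsection{Functions of bounded variation}\label{sec:BV}
For $f\in\Test(\XX)$, the function $|\nabla f-(E_af)\nabla u^a|^2$ is quasi-continuous and vanishes a.e.\ on $U$. By (P1) it vanishes q.e.\ on $U$. So $\nabla u^1,\dots,\nabla u^n$ is a basis of the capacitary tangent module on $U$, and $(G^{1/2})_{ab}E_b$, $a=1,\dots,n$, is an orthonormal basis.

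\begin{proof}[Proof of Theorem \ref{thm:BV}]
Let $\phi\in C_c^\infty(\RR^n)$. The field $Y:=(\phi\circ u)\zeta e^{-w}E_a$ is admissible, and \eqref{eq:chain} gives $\dive Y=e^{-w}E_a((\phi\circ u)\zeta)$. By \eqref{eq:GG} and property (b),
\[
\int\hat F\,\partial_a(\phi\hat\zeta)\de\LL^n=-\int(\phi\circ u)\,\zeta e^{-w}E_a\cdot\nu_F\de|\DD F| .
\]
Since $\zeta=0$ holds $|\DD F|$-a.e.\ outside $U$, this is \eqref{eq:BV}.

For the converse, let $H_j$ be mollifications of $H$. Then $\zeta\,(H_j\circ u)\to\zeta\,(H\circ u)$ in $L^1$, and
\[
\int|\nabla(\zeta\,(H_j\circ u))|\de\mass\le C\|\nabla\zeta\|_{L^2}\|H\|_{L^2}+C|\DD H|(\RR^n).\qedhere
\]
\end{proof}

The same proof applies on the larger sets $U_0$, with $e^{-w\circ u^{-1}}$ in place of $\rho^{-1}$.

\begin{rem}\label{rem:rank}
By \eqref{eq:BV}, the singular part of $\DD\widehat{\zeta F}$ is $\rho^{-1}u_*\big(\zeta\,(E_a\cdot\nu_F)_a\,|\DD F|^s\big)$. Take for $\zeta$ a defining function of $U$. By Alberti's theorem, $\nu_F$ has rank one $|\DD F|^s$-a.e.\ on $U$, and hence on $\XX$ by item iv). Truncating the components of $F$ removes the assumption $F\in L^2$. This recovers the main theorem of \cite{ABP}.
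\end{rem}

For the last proof we use the Euclidean theorem of \cite{ADM}. It states that, for every ball $B\subseteq\RR^n$, the Euclidean counterpart $\FF^e(\cdot,B)$ of $\FF_f$ is lower semicontinuous on $\BV(B)^k$ under $L^1$ convergence. Recall also that $f$ is Lipschitz, being rank-one convex with linear growth. The same is then true of $f^\infty$.

\begin{proof}[Proof of Theorem \ref{thm:relax}]
\textbf{Step 1: Freezing the coefficients.} Fix $\eps>0$. Since $G$ and $w$ are quasi-continuous, we can subdivide the charts and change coordinates linearly so that $|G^{1/2}-I|\le\eps$ and $|w-w_0|\le\eps$ on each domain $U$. Here $w_0$ is a constant depending on the chart.

With $\eta$ and $U_0$ as in Section \ref{sec:manifold}, put $H:=\widehat{\eta F}$ and $H_i:=\widehat{\eta F_i}$. By \eqref{eq:BV}, for every Borel set $A\subseteq U$,
\begin{equation}\label{eq:freeze}
\big|\FF_f(F,A)-e^{w_0}\FF^e(H,u(A))\big|\le C_f\,\eps\,(\mass+|\DD F|)(A).
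\end{equation}
The same estimate holds for $F_i$ and $H_i$.

\textbf{Step 2: Lower semicontinuity on quasi-open sets.} Let $A\subseteq U$ be quasi-open, with defining function $\zeta$. We use De Giorgi's slicing argument. For integers $0\le j<J$, put
\[
\zeta_j:=\min\{(J^2\zeta-j)^+,1\},\qquad S_j:=\{0<\hat\zeta_j<1\},\qquad H_{i,j}:=H+\hat\zeta_j(H_i-H).
\]
By \eqref{eq:BV},
\[
\DD H_{i,j}=\hat\zeta_j\DD H_i+(1-\hat\zeta_j)\DD H+(H_i-H)\otimes\nabla\hat\zeta_j\,\LL^n.
\]
The last term tends to zero in $L^1$ as $i\to\infty$. Apply the Euclidean theorem to $H_{i,j}\to H$ on a large ball, and cancel the contribution of $\{\hat\zeta_j=0\}$ from both sides. We get
\[
\FF^e(H,\{\hat\zeta\ge1/J\})\le\liminf_{i\to\infty}\Big(\FF^e(H_i,u(A))+C\big(\LL^n+|\DD H|+|\DD H_i|\big)(S_j)\Big).
\]
The sets $S_j$ are disjoint subsets of $u(A)$. Averaging over $j$ and letting $J\to\infty$, we obtain
\begin{equation}\label{eq:lsc}
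\FF^e(H,u(A))\le\liminf_{i\to\infty}\FF^e(H_i,u(A)).
\end{equation}

\textbf{Step 3: The lower bound.} Let $\xi_1,\xi_2,\dots$ be defining functions of the domains in Step 1. For $t>0$, the sets
\[
A_l:=\{\xi_l>t\}\cap\bigcap_{l'<l}\{\xi_{l'}<t\}
\]
are quasi-open and disjoint. For all but countably many $t$, they cover $\bigcup_l\{\xi_l>t\}$ up to an $(\mass+|\DD F|)$-null set. Sum \eqref{eq:lsc} over these sets, using \eqref{eq:freeze}. Then let $t\searrow0$, using item iv) of Theorem \ref{thm:main}, and finally let $\eps\searrow0$. This proves the first assertion.

\textbf{Step 4: The area along the heat flow.} Let $\mathcal S(F):=\int\sqrt{1+\alpha^2}\de\mass+|\DD F|^s(\XX)$. The Hodge heat flow $\vec P_t$ is self-adjoint and satisfies $\vec P_t\nabla=\nabla P_t$ and $|\vec P_tv|^2\le e^{-2Kt}P_t|v|^2$, see \cite{Gig}. Hence, for a Lipschitz map $F'$ and a bounded $k$-tuple $v$ of vector fields,
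\[
\int\nabla P_tF'\cdot v\de\mass\le e^{-Kt}\int(P_t|v|^2)^{1/2}|\nabla F'|\de\mass .
\]
The function $P_t|v|^2$ is continuous. Passing to the limit along an optimal sequence in the definition of $|\DD F|(\XX)$, we get the same inequality for $F$, with $|\DD F|$ in place of $|\nabla F'|\mass$.

If $v_0\ge0$ and $v_0^2+|v|^2\le1$, then $(P_tv_0)^2+P_t|v|^2\le1$. Add $\int v_0\de\mass=\int P_tv_0\de\mass$ to both sides and take the supremum over $(v_0,v)$. This yields
\begin{equation}\label{eq:area}
\int\sqrt{1+|\nabla P_tF|^2}\de\mass\le e^{|K|t}\mathcal S(F).
\end{equation}

\textbf{Step 5: The upper bound.} We follow a standard proof of Reshetnyak's continuity theorem. Set $\bar f(\tau,A):=|\tau|f(A/|\tau|)$ for $\tau\ne0$, and $\bar f(0,A):=f^\infty(A)$. This function is upper semicontinuous, positively $1$-homogeneous and $O(n)$-invariant. It is therefore a decreasing limit of positively $1$-homogeneous, $O(n)$-invariant functions $h$ that are smooth away from the origin.

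Fix such an $h$. For large $\lambda$, the function $\lambda|(\tau,A)|-h(\tau,A)$ is convex and non-negative. So the first assertion applies to the integrand $\lambda\sqrt{1+|A|^2}-h(1,A)$. Combining it with \eqref{eq:area}, we find
\[
\limsup_{t\searrow0}\int f(\nabla P_tF)\de\mass\le\limsup_{t\searrow0}\int h(1,\nabla P_tF)\de\mass\le\int h(1,\alpha\nu_F)\de\mass+\int h(0,\nu_F)\de|\DD F|^s.
\]
As $h\searrow\bar f$, the right-hand side tends to $\FF_f(F,\XX)$.
\end{proof}

\appendix
\section{Sharpness of the codimension estimate}\label{sec:app}
For $n\ge3$ we construct an $\RCD(-\pi,n+1)$ space of essential dimension $n$ with $\HH^{-2}(\Reg_n\setminus\Reg_n^*)>0$. The construction is a time change in the sense of \cite{HS}.

Let $\mathbb T^2\times\mathbb T^{n-2}$ be the unit flat torus, with metric $g_0$. Let $v\ge1$ solve $-\Delta v=2\pi(\delta_0-1)$ on $\mathbb T^2$, so that $v(y)=\log(1/|y|)+O(1)$ near the origin. Put
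\[
\theta:=\frac1{(n-1)(n-2)},\qquad v_t:=P_tv,\qquad\phi_t:=\theta\log v_t,\qquad g_t:=e^{2\phi_t}g_0,\qquad\mass_t:=e^{2\phi_t}\LL^n .
\]
Then $\mass_t=e^{-\Phi_t}\vol_{g_t}$ with $\Phi_t=(n-2)\phi_t$. The formulas for a conformal change give
\[
\Ric_{g_t}+\Hess_{g_t}\Phi_t-\mathrm d\Phi_t\otimes\mathrm d\Phi_t=-(\Delta\phi_t)g_0-\theta^{-1}\mathrm d\phi_t\otimes\mathrm d\phi_t\ge-\theta\frac{\Delta v_t}{v_t}g_0\ge-\pi g_t .
\]
So these weighted manifolds are $\RCD(-\pi,n+1)$.

As $t\searrow0$, the functions $v_t-2\pi t$ increase to $v$. The length distance $\dist$ of $v^{2\theta}g_0$ is finite and continuous on the torus. Hence the distances of $g_t$ converge uniformly to $\dist$, while $\mass_t\to\mass:=v^{2\theta}\LL^n$. By stability, the limit is $\RCD(-\pi,n+1)$.

Let $x\in S:=\{0\}\times\mathbb T^{n-2}$ and put $\ell:=\log(1/r)$. Dilate the Euclidean coordinates around $x$ by $1/r$. On bounded sets, the function $v/\ell$ is at least $1-o(1)$ and at most $2+\log^+(1/|y|)$. It tends to $1$ locally uniformly away from $\{y=0\}$. It follows that the blow-ups of $(\dist,\mass)$ at the scales $\tau:=r\ell^\theta$ converge to $\RR^n$, so $x\in\Reg_n$. It also follows that $\mass(B_\tau(x))\sim\omega_nr^n\ell^{2\theta}$. Therefore
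\[
\Theta_n(x)=\lim_{r\searrow0}\ell^{(2-n)\theta}=0,\qquad\frac{\mass(B_\tau(x))}{\tau^2}\sim\omega_nr^{n-2}.
\]
Thus $S\subseteq\Reg_n\setminus\Reg_n^*$, and $\HH^{-2}(S)$ is comparable to the Euclidean $(n-2)$-dimensional measure of $S$, which is positive.

\end{document}
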